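\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\G{\Gamma}
\def\La{\Lambda}
\def\D{\Delta}
\def\de{\delta}
\def\g{\gamma}
\def\CP{{\cal P}}
\def\CN{{\cal N}}
\def\CM{{\cal M}}
\def\CU{{\cal U}}
\def\gu{\mathfrak{u}}
\def\fd{{\rm fd}}
\def\hd{{\rm hd}}
\def\trdeg{{\rm tr.deg}\,}
\def\SL{{\rm SL}}
\def\SO{{\rm SO}}
\def\Rad{{\rm Rad}}

\begin{document}

\title{The polynomial Auslander problem in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G$ be a group of polynomial automorphisms of $\R^n$ that acts properly discontinuously with compact quotient. No bound on the degrees of its elements is assumed. It is proved that, for $n\leq 4$, the group $\G$ is virtually polycyclic and has bounded degree. This was known for $n\leq 2$. For arbitrary $n$, the same conclusion is shown to hold unless $\G$ contains a non-abelian free subgroup of bounded degree.

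\medskip

{\em Key Words: Auslander conjecture, polynomial crystallographic group, polynomial automorphism, unipotent group, semidegree.}

{\em Mathematics subject classification 2020: 20H15, 14R10, 57S30, 20J05.}

$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Bounded groups of polynomial automorphisms.
\item Families of semidegrees.
\item A crystallographic group without bounded free subgroups is virtually polycyclic.
\item The non-solvable bounded subgroups in dimension four.
\item The polynomial crystallographic groups in dimension at most four.
\end{enumerate}
\end{abstract}

\section{Introduction}

The following notation is fixed: $P:=\R[x_1,\ldots,x_n]$ is the algebra of functions on the real affine space $\A^n$; $G_n$ is the group of polynomial maps $\R^n\to\R^n$ with polynomial inverse, acting on $P$ by $gf:=f\circ g^{-1}$; algebraic groups are linear and defined over $\R$, and their connectedness refers to the Zariski topology; $h(\La)$ is the Hirsch length of a polycyclic group $\La$; $\hd$ is the homological dimension of a group over $\Q$; `proper' means properly discontinuous.

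A subgroup of $G_n$ is {\em bounded} if the degrees of its elements are bounded, and {\em locally bounded} if its finitely generated subgroups are bounded. It is a {\em polynomial crystallographic group} if it acts properly on $\R^n$ with compact quotient.

\medskip

{\bf The polynomial Auslander problem}. The Auslander conjecture \cite{Aus} predicts that crystallographic groups of {\em affine} maps are virtually polycyclic. It was proved by Fried and Goldman \cite{FG} for $n=3$, by Tomanov \cite{Tom} for $n\leq 5$, and by Abels, Margulis and Soifer \cite{AMS} for $n\leq 6$. Not every torsion-free polycyclic group is affine crystallographic \cite{Ben}. On the other hand, Dekimpe and Igodt \cite{DI} showed that every virtually polycyclic group has a bounded polynomial crystallographic action, and Benoist and Dekimpe \cite{BD} showed that any two such actions are conjugate in $G_n$. The converse question is the polynomial Auslander problem: {\em is every polynomial crystallographic group virtually polycyclic?}

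For $n=2$, the problem was studied by Dekimpe \cite{Dek} and settled by Cantat and Lamy \cite{CL}, using the amalgamated product structure of $G_2$. For $n\geq 3$, the earlier results known to us concern subgroups of an algebraic group whose maximal reductive subgroup has a fixed point. In particular, they apply only to bounded groups. In that setting, Dekimpe and Petrosyan \cite{DP} gave a positive answer for $n\leq 3$, Tomanov \cite{Tom} announced one for $n=4$, and both papers treat the case where the simple factors have real rank at most one.

We prove the following results, with no assumption on degrees or fixed points.
\begin{itemize}
\item (Theorem \ref{main}) {\em For $n\leq 4$, every polynomial crystallographic subgroup of $G_n$ is bounded and virtually polycyclic.}
\item (Theorem \ref{alln}) {\em For every $n$, a polynomial crystallographic subgroup of $G_n$ either is bounded and virtually polycyclic, or contains a bounded non-abelian free subgroup.}
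\end{itemize}
Analogues of the first two Bieberbach theorems follow for $n\leq 4$ (Corollary \ref{bieb}). Bounded free groups can act properly already on $\R^3$, by Margulis \cite{Mar}, so the first theorem is not a special case of the second. The problem for $n\geq 5$ is not settled here.

\medskip

{\bf The strategy of the proof}. A polynomial crystallographic group $\G$ has $\hd(\G)=n$. Assuming that the conclusion fails, we show that $\hd(\G)\leq n-1$ by letting $\G$ act on the poset of its bounded subgroups.

A bounded polycyclic subgroup $\La$ determines a unipotent group $U$ whose algebra of invariants $P^U$ has transcendence degree $n-h(\La)$. For a finitely generated group that normalizes $\La$, boundedness can be tested on $P^U$ (Section \ref{SB}). Degree functions on $P^U$, taken up to a scalar, vary in at most $n-h(\La)-1$ dimensions (Section \ref{SD}). As a result, $\La$ contributes to the homology of $\G$ only in degrees at most
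$$h(\La)+(n-h(\La)-1)=n-1.$$
This is made precise in Section \ref{SH}. A space of valuations of dimension $n-1$ was used by Lamy and Przytycki \cite{LP} to study the tame automorphism group. Here no generators of $G_n$ are needed.

\medskip

{\bf The non-solvable bounded subgroups}. For $n=4$, these are described in Section \ref{SN}. Their Levi factor is $\SO(2,1)$, and each of them lies in at most two maximal locally bounded subgroups of $\G$. In Section \ref{SM}, we deduce that they cannot carry the fundamental class either.

\section{Bounded groups of polynomial automorphisms}\label{SB}

This section contains a reduction to a convenient subgroup of finite index, tests for boundedness, and the properties of solvable bounded groups that are needed later.

A subgroup $\D\subseteq G_n$ is bounded iff it acts locally finitely on $P$. In this case it preserves a finite dimensional subspace that generates $P$. Its Zariski closure $\overline{\D}$ in the linear group of this subspace acts faithfully on $\A^n$ and does not depend on the subspace. We view the Lie algebra of $\overline\D$ as a Lie algebra of derivations of $P$. The following standard facts are used.

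\medskip

(F1) A group acting freely and properly on $\R^e$ has cohomological dimension at most $e$, with equality iff the quotient is compact \cite[Ch.~VIII]{Bro}. For a torsion-free polycyclic group, this dimension and $\hd$ are equal to the Hirsch length.

(F2) The orbits of a unipotent group $U$ on $\A^n$ are closed and are affine spaces. The algebra $P^U$ is algebraically closed in $P$, and $n-\trdeg P^U$ is the maximal dimension of an orbit. If $\trdeg P^U=1$ then $P^U=\R[z]$ for some $z$ (see \cite{Zak}).

(F3) A torus, possibly trivial, acting on a real form of an affine space has a real fixed point. Indeed, its complex fixed locus has Euler characteristic $1$, so complex conjugation cannot act freely on it.

\medskip

{\bf Neat groups}. Call a subgroup of $G_n$ {\em neat} if all its bounded subgroups have connected Zariski closure. A neat group is torsion-free. The next proof uses the congruence subgroups of Bass and Lubotzky \cite{BL}, in the $p$-adic form found in \cite{CX}.

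\begin{lemma}\label{neat}
Every finitely generated subgroup of $G_n$ has a neat subgroup of finite index.
\end{lemma}

{\it Proof}. The ring generated by the coefficients of the generators and of their inverses embeds in $\Z_p$ for some odd prime $p$ \cite{Cas}. Take the kernel of the resulting action on $(\Z/p^2)^n$. An element $\g$ of this kernel satisfies $\g(0)\equiv 0$ mod $p^2$ and $d\g(0)\equiv {\rm id}$ mod $p$. So $\tilde\g(x):=p^{-1}\g(px)$ has coefficients in $\Z_p$ and is congruent to the identity mod $p$. Hence $\|\tilde\g f-f\|\leq |p|\,\|f\|$ for the Gauss norm on $\overline{\Q}_p[x_1,\ldots,x_n]$. All the eigenvalues of $\g$ on polynomials therefore lie in the torsion-free group $\{\lambda : |\lambda-1|\leq |p|\}$. If $\langle\g\rangle$ is bounded, it follows that $\overline{\langle\g\rangle}$ is connected. Thus every element of a bounded subgroup $\D$ of the kernel lies in the identity component of $\overline\D$. $\Box$

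\begin{lemma}\label{bdd}
Let $\D$ be a subgroup of $G_n$.
\begin{enumerate}
\item Let $B\subseteq P$ be a $\D$-stable subalgebra. If $\D$ preserves a finite dimensional subspace that contains a transcendence basis of $B$ then $\D$ acts locally finitely on $B$.
\item If $\D$ is finitely generated then an extension of locally finite $\D$-modules is locally finite.
\item Suppose that $\D$ is finitely generated, normalizes a unipotent group $U$ of automorphisms of $\A^n$, and acts locally finitely on $P^U$. Then $\D$ is bounded.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. An element $f\in B$ satisfies an equation $\sum_{i\leq m}a_if^i=0$, where $a_m\neq 0$ and the $a_i$ are polynomials in the transcendence basis. Applying $g\in\D$ and comparing degrees gives $\deg(gf)\leq\max_i\deg(ga_i)$. The right-hand side is bounded independently of $g$.

2. Let $M'$ and $M/M'$ be locally finite, and let $f\in M$. Choose a finite dimensional subspace $F\ni f$ whose image in $M/M'$ is $\D$-stable. There is a finite dimensional submodule $F'\subseteq M'$ with $gF\subseteq F+F'$ for all $g$ in a finite symmetric generating set. Then $F+F'$ is $\D$-stable.

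3. Let $\gu={\rm Lie}(U)$ and $P_{(j)}:=\{f\in P\mid \gu^{j+1}f=0\}$. These $\D$-modules exhaust $P$, and $P_{(j)}/P_{(j-1)}$ embeds in the locally finite module ${\rm Hom}(\gu^{\otimes j},P^U)$. Now apply statement 2. $\Box$

\medskip

{\bf The poset $\CP$}. A polynomial crystallographic group is finitely generated. Being bounded and being virtually polycyclic are both inherited by overgroups of finite index. By Lemma \ref{neat}, we may therefore make the following assumption in all the proofs.

\medskip

{\em The group $\G\subseteq G_n$ is a neat polynomial crystallographic group. In particular, it acts freely on $\R^n$.}

\medskip

A bounded subgroup $\La\subseteq\G$ is called {\em closed} if $\La=\G\cap\overline\La(\R)$. Let $\CP$ be the poset of closed bounded subgroups of $\G$, and let $\CN\subseteq\CP$ consist of the non-solvable ones. The group $\G$ acts on both by conjugation.

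Each bounded subgroup $\D\subseteq \G$ lies in a least member of $\CP$, its {\em closure} $\G\cap\overline\D(\R)$. Connectedness of Zariski closures has three immediate consequences. Every member of $\CP$ is the closure of a finitely generated subgroup. A proper inclusion in $\CP$ has infinite index. A virtually solvable member of $\CP$ is solvable.

The next lemma is close to arguments in \cite[Section 2]{DP} and \cite[Section 2]{Tom}.

\begin{lemma}\label{solv}
Let $\La\in\CP$ be solvable, and write $\overline\La=T\ltimes U$ with $T$ a torus and $U$ unipotent. Then $\La$ is polycyclic and
$$\dim U=h(\La),\qquad \trdeg P^U=n-h(\La).$$
For every real fixed point $o$ of $T$, the orbit $Uo$ has dimension $h(\La)$, and $\La$ acts cocompactly on its real points. In particular, if $h(\La)=n$ then $\La$ has finite index in $\G$.
\end{lemma}

{\it Proof}. The group $\La$ is discrete in the solvable Lie group $\overline\La(\R)$, so it is polycyclic \cite[Ch.~III]{Rag}. The group $[\La,\La]$ is Zariski dense in the unipotent group $U':=[\overline\La,\overline\La]$, and $\La/[\La,\La]$ has Zariski dense image in the vector group $U/U'$. Hence $\dim U\leq h(\La)$.

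A point $o$ exists by (F3). The group $\La$ acts freely and properly on the real points of the affine space $\overline\La o=Uo$. By (F1), $h(\La)\leq\dim Uo\leq\dim U$. So equalities hold, and the remaining claims follow from (F1) and (F2). $\Box$

\section{Families of semidegrees}\label{SD}

Here semidegrees are used to construct equivariant maps into complexes of small dimension (Proposition \ref{compress}).

A {\em semidegree} is a function $\de:P\setminus\{0\}\to[0,\infty)$, extended by $\de(0)=-\infty$, such that
$$\de(\R^*)=0,\qquad \de(fg)=\de(f)+\de(g),\qquad \de(f+g)\leq\max\{\de(f),\de(g)\}.$$
A family $(\de_s)_{s\in S}$ of semidegrees, indexed by a compact space $S$, is {\em admissible} if

(a) for each $f\neq 0$, the function $s\mapsto\de_s(f)$ is continuous;

(b) only finitely many such functions arise when $f$ runs through a finite dimensional subspace;

(c) there is $\varepsilon>0$ with $\de_s(f)\geq\varepsilon\deg f$ for all $s$ and $f$.

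\noindent Admissibility is preserved by the action $(g\de)(f):=\de(g^{-1}f)$ of $G_n$. It is also preserved when finitely many families on closed subsets are glued together.

The first step of the next proof is the contraction by growing discs that is familiar from Berkovich spaces \cite{Ber}.

\begin{lemma}\label{cone}
Let $\D$ be a bounded group with $\overline\D$ connected. Every admissible family of $\D$-invariant semidegrees on $S$ extends to such a family on the cone over $S$. (The cone over the empty set is a point.)
\end{lemma}

{\it Proof}. First we ignore invariance. Choose $r_0>0$ with $\de_s(x_i)\leq r_0$ for all $s$ and $i$. For $r\in[-\infty,r_0]$, put
$$\de_{s,r}(f):=\max_\alpha\big(\de_s(\partial^\alpha f)+r|\alpha|\big),$$
where the term with $\alpha=0$ is $\de_s(f)$. For finite $r$, this is obtained by extending $\de_s$ to $P[y_1,\ldots,y_n]$, with each $y_i$ of weight $r$, and evaluating on $f(x+y)$. So it is a semidegree. The family is admissible and $\de_{s,-\infty}=\de_s$. Moreover, $\de_s(\partial^\alpha f)\leq r_0(\deg f-|\alpha|)$, with equality for some $\alpha$ with $|\alpha|=\deg f$. Hence $\de_{s,r_0}=r_0\deg$ for all $s$, and we have a family on the cone.

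Now replace each member $\de$ of this family by
$$\de^\D(f):=\max_{g\in\D}\de(gf).$$
To see that this is a semidegree, consider the coaction $P\to\R[\overline\D]\otimes P$, $f\mapsto\sum a_i\otimes f_i$, written with linearly independent $a_i$. Since $\D$ is Zariski dense, the $f_i$ span the same space as $\D f$. So $\de^\D(f)=\max_i\de(f_i)$. This is the degree of $\sum a_i\otimes f_i$ for the filtration of $\R[\overline\D]\otimes P$ induced by $\de$. The associated graded algebra $\R[\overline\D]\otimes{\rm gr}_\de P$ is a domain, because $\overline\D$ is geometrically integral. Thus $\de^\D$ is a $\D$-invariant semidegree.

Conditions (a) and (b) persist because $\D$ acts locally finitely, and (c) persists because $\de^\D\geq\de$. The family on $S$ has not changed. $\Box$

\medskip

{\bf The complexes $E(B)$}. Fix $\La\in\CP$, let $N$ be its normalizer in $\G$, and let $B\subseteq P$ be an $N$-stable subalgebra. Consider the poset of finite dimensional $\La$-stable subspaces of $B$ that contain a transcendence basis of $B$. Let $E(B)$ be its order complex, whose simplices are the finite chains of such subspaces. The group $N/\La$ acts on $E(B)$, and the stabilizer of a simplex fixes it pointwise.

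\begin{proposition}\label{compress}
Let $d:=\trdeg B\geq 1$. There is a continuous $N$-map $\pi:E(P)\to E(B)$ with the following property. For every $N$-subcomplex $K$ with finitely many orbits of simplices, $\pi|_K$ is $N$-homotopic to a map into the $(d-1)$-skeleton of $E(B)$.
\end{proposition}

{\it Proof}. The stabilizers in $N$ of simplices of $E(P)$ are bounded by Lemma \ref{bdd}.(1), and their Zariski closures are connected. Apply Lemma \ref{cone} to one simplex in each orbit, by induction on dimension. This gives an $N$-equivariant family $(\de_s)_{s\in E(P)}$ that is admissible on every closed simplex. Each $\de_s$ is $\La$-invariant.

The spaces $F_s(t):=\{f\in B\mid\de_s(f)\leq t\}$ are $\La$-stable and finite dimensional. Let $m(s)>0$ be the least $t$ such that $F_s(t)$ contains a transcendence basis of $B$. Define
$$\pi(s):=\frac{1}{m(s)}\int_{m(s)}^{2m(s)}[F_s(t)]\,dt.$$
This is a convex combination of the vertices $[F]$ of a finite chain, so it is a point of $E(B)$. The map $\pi$ is equivariant.

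{\em Claim 1: $\pi$ is continuous.} Let $s$ run through a closed simplex. Then $m(s)$ is bounded above, so by (c) all the spaces in the integral lie in one finite dimensional space $F\subseteq B$. By (b), the set $F\setminus\{0\}$ is partitioned into finitely many classes $C_j$ according to the function $\varphi_j(s)=\de_s(f)$, $f\in C_j$. Each space $F'$ that occurs in the integral is a union of classes and $\{0\}$, so there are finitely many of them. For $t\leq 2m(s)$, we have $F_s(t)=F'$ iff
$$\max_{C_j\subseteq F'}\varphi_j(s)\leq t<\min_{C_j\not\subseteq F'}\varphi_j(s).$$
Also, $m(s)$ is the minimum of the left-hand side over all $F'$. So $m$ and the barycentric coordinates of $\pi$ are continuous.

{\em Claim 2: in each simplex, the image of $\pi$ lies in a countable union of affine subspaces of dimension at most $d-1$.} Elements of $B$ with $\Q$-linearly independent semidegrees are algebraically independent, since distinct monomials in them have distinct semidegrees. Hence $\de_s(B\setminus\{0\})$ spans a $\Q$-space of dimension at most $d$ (Abhyankar's inequality). After multiplication by $m(s)$, the barycentric coordinates of $\pi(s)$ belong to this space. So the vector of these coordinates lies in a linear subspace of dimension at most $d$ defined over $\Q$. The sum of the coordinates is $1$, and the claim follows.

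The set $\pi(K)$ lies in a finite dimensional $N$-subcomplex. Suppose that its dimension is at least $d$. In each top-dimensional simplex, choose equivariantly an interior point outside the subspaces of Claim 2, and project radially from it to the boundary. The new map is $N$-homotopic to the old one and still has the property in Claim 2. After finitely many steps, its image lies in the $(d-1)$-skeleton. $\Box$

\section{A crystallographic group without bounded free subgroups is virtually polycyclic}\label{SH}

In this section, the problem is reduced in every dimension to two estimates on $\CN$ (Proposition \ref{crit}), and Theorem \ref{alln} is deduced.

\medskip

{\bf Flat dimension}. For a group $W$ and a non-negative chain complex $C$ of $\Q W$-modules, put
$$\fd_W(C):=\sup\{i\mid H_i(W;C\otimes_\Q M)\neq 0\ \text{for some $\Q W$-module }M\},$$
where $H_i$ is hyperhomology and $\sup\emptyset=-\infty$. Thus $\fd_W(\Q)=\hd(W)$. This number is invariant under quasi-isomorphisms. An upper bound for it is preserved by direct sums and, by Shapiro's lemma, by restriction and induction. For an exact sequence $0\to C'\to C\to C''\to 0$,
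\begin{equation}\label{ses}
\fd(C)\leq\max\{\fd(C'),\fd(C'')\},\qquad \fd(C'')\leq\max\{\fd(C),\fd(C')+1\}.
\end{equation}
If a normal subgroup $\La$ of $N$ acts trivially on $C$ then the Hochschild--Serre spectral sequence gives
\begin{equation}\label{HS}
\fd_N(C)\leq\hd(\La)+\fd_{N/\La}(C).
\end{equation}

{\bf The complexes $C[X]$}. A subset of a poset is {\em upper} if it is closed under passing to larger elements. Let $X=\CU\setminus\CU'$, where $\CU'\subseteq\CU$ are upper subsets of $\CP$. We write $C[X]$ for the rational chain complex of the pair of order complexes $(|\CU|,|\CU'|)$. Its basis consists of the chains $\La_0\subsetneq\cdots\subsetneq\La_k$ in $\CP$ with $\La_0\in X$, and it depends only on $X$. If $X'$ is an upper subset of $X$ then the sequence
\begin{equation}\label{upper}
0\to C[X']\to C[X]\to C[X\setminus X']\to 0
\end{equation}
is exact. If $X$ is an antichain then $C[X]=\bigoplus_{\La\in X}C[\{\La\}]$.

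For $\La\in\CP$, let $N_\La$ be its normalizer in $\G$, and put
$$W_\La:=N_\La/\La,\qquad X_\La:=\{\La'\in\CP\mid \La'\cap N_\La=\La\}.$$
So $X_\La$ consists of $\La$ and the overgroups in which $\La$ is self-normalizing. The group $W_\La$ acts on $C[X_\La]$ and on $C[\{\La\}]$.

\begin{proposition}\label{key}
Let $\La\in\CP$ be solvable with $h(\La)<n$. Then $\fd_{W_\La}C[X_\La]\leq n-1-h(\La)$.
\end{proposition}

{\it Proof}. Write $N=N_\La$ and $W=W_\La$. Let $U$ be the unipotent radical of $\overline\La$ and $B:=P^U$. The group $N$ normalizes $U$, and $d:=\trdeg B=n-h(\La)$ by Lemma \ref{solv}. Put $E:=E(P)$ and $E':=E(B)$. Let $E_*\subseteq E$ and $E'_*\subseteq E'$ be the subcomplexes of points with non-trivial stabilizer in $W$. We use repeatedly that a non-empty directed poset is contractible.

{\em Step 1: $C[X_\La]$ is $W$-equivariantly quasi-isomorphic to the chain complex of $(E,E_*)$.} To a simplex $\sigma$ of $E$ assign the group $\G_\sigma$ of all elements of $\G$ that preserve each subspace in $\sigma$. It is closed and bounded, by Lemma \ref{bdd}.(1). We obtain an equivariant order-reversing map from the poset of simplices to $\CP_{\geq\La}$. For $\La'\supseteq\La$, the preimage of $\CP_{\geq\La'}$ is the subcomplex spanned by the $\La'$-stable subspaces. These form a non-empty directed poset. By Quillen's fibre lemma \cite[Proposition 1.6]{Qui}, the map is a homotopy equivalence over every upper subset of $\CP_{\geq\La}$. It remains to note that the preimage of $\CP_{\geq\La}\setminus X_\La$ is $E_*$.

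{\em Step 2: the map $\pi:(E,E_*)\to(E',E'_*)$ of Proposition \ref{compress} is a homology isomorphism.} Both $E$ and $E'$ are contractible. The subcomplexes $E_*$ and $E'_*$ are the unions of the fixed sets of the elements of $N\setminus\La$. A finite intersection of these sets is the fixed set of a finitely generated group $\D=\langle\La,g_1,\ldots,g_r\rangle\subseteq N$. If $\D$ is bounded then $E^\D$ and $E'^\D$ are both contractible. If $\D$ is not bounded then both are empty, by Lemma \ref{bdd}.(1,3). The Mayer--Vietoris sequence and passage to the direct limit show that $E_*\to E'_*$ is a homology isomorphism.

{\em Step 3.} Let $M$ be a $\Q W$-module and $i\geq d$. By Step 2, the map $\pi$ induces an isomorphism of equivariant homology groups
$$H_i^W(E,E_*;M)\to H_i^W(E',E'_*;M).$$
Every class on the left comes from a $W$-subcomplex $K$ with finitely many orbits of simplices. An equivariant homotopy sends $K\cap E_*$ into $E'_*$. So, by Proposition \ref{compress}, the image of the class comes from the $(d-1)$-skeleton of $(E',E'_*)$. The relative chain complex of this skeleton consists of free $\Q W$-modules in degrees less than $d$. Hence the image is zero, and so is the class. By Step 1, $\fd_WC[X_\La]\leq d-1$. $\Box$

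\begin{proposition}\label{crit}
Suppose that

{\rm (i)} $\fd_\G C[\CN]\leq n-1$, and

{\rm (ii)} $\fd_{W_\La}C[X_\La\cap\CN]\leq n-2-h(\La)$ for all solvable $\La\in\CP$.

\noindent Then $\G$ is bounded and virtually polycyclic.
\end{proposition}

{\it Proof}. By Lemma \ref{solv}, it is enough to find a solvable $\La\in\CP$ with $h(\La)=n$. Suppose that there is none. For $0\leq j<n$, let $\CP_j$ be the set of solvable members of $\CP$ of Hirsch length $j$. It is an antichain. We show by descending induction on $h=h(\La)$ that
\begin{equation}\label{single}
\fd_{W_\La}C[\{\La\}]\leq n-1-h\qquad\text{for all }\La\in\CP_h.
\end{equation}

By (\ref{upper}), the complex $C[X_\La\setminus\{\La\}]$ has a finite filtration with factors $C[X_\La\cap\CN]$ and $C[X_\La\cap\CP_j]$, $h<j<n$. The factor with index $j$ is a direct sum of complexes induced from the complexes $C[\{\La'\}]$, $\La'\in X_\La\cap\CP_j$, over the groups $(N_\La\cap N_{\La'})/\La$. Such a group embeds in $W_{\La'}$, because $\La'\cap N_\La=\La$. By induction, this factor has flat dimension at most $n-1-j\leq n-2-h$. Together with (ii), this gives
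$$\fd_{W_\La}C[X_\La\setminus\{\La\}]\leq n-2-h.$$
Now (\ref{single}) follows from (\ref{ses}), (\ref{upper}) and Proposition \ref{key}.

By (\ref{HS}) and (\ref{single}), $\fd_\G C[\CP_j]\leq n-1$ for every $j$. The complex $C[\CP]$ is filtered with factors $C[\CN]$ and $C[\CP_j]$. So $\fd_\G C[\CP]\leq n-1$, by (i). The poset $\CP$ has the least element $\{1\}$, hence $C[\CP]$ is quasi-isomorphic to $\Q$. Therefore $\hd(\G)\leq n-1$. This is impossible, since the closed aspherical manifold $\R^n/\G$ has non-zero $n$th homology with coefficients in the rational orientation module. $\Box$

\begin{theorem}\label{alln}
Let $n\geq 1$. A polynomial crystallographic subgroup of $G_n$ that contains no bounded non-abelian free subgroup is bounded and virtually polycyclic.
\end{theorem}

{\it Proof}. Pass to a neat subgroup of finite index. Bounded groups are linear over $\R$, so $\CN=\emptyset$ by the Tits alternative \cite{Tit}. Proposition \ref{crit} applies. $\Box$

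\section{The non-solvable bounded subgroups in dimension four}\label{SN}

In this section $n=4$. We determine the Levi factors and the radicals of the groups in $\CN$ (Propositions \ref{levi} and \ref{rad}), and then their locally bounded overgroups (Proposition \ref{max}).

Let $\La\in\CN$ and $H:=\overline\La$. Let $J$ be the last term of the derived series of $H$. It is a non-trivial connected perfect group, and $\D:=\La\cap J(\R)$ is Zariski dense in it. Write
$$J=L\ltimes U,\qquad \gu:={\rm Lie}(U),$$
with $L$ semisimple and $U$ unipotent. As $J$ is perfect, it is generated by the conjugates of $L$, and the $L$-module $\gu/[\gu,\gu]$ has no trivial summand.

By a theorem of Panyushev \cite{Pan}, every algebraic action of a connected semisimple group on $\C^4$ is linearizable. So the fixed locus $F$ of $L$ is a real form of an affine space, and it has a real point by (F3). Let $o$ be any real point of $F$. The representation of $L$ on $T_o\A^4$ is faithful.

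\begin{lemma}\label{list}
The $L$-module $T_o(Uo)$ is non-trivial and has a zero weight. The group $L$ is $\SO(2,1)$, $\SL_3$ or $\SL_2$, and $T_o\A^4$ is the sum of its standard module and a trivial module.
\end{lemma}

{\it Proof}. Let $O:=Uo=Jo$. If the reductive group $L$ acted trivially on $T_oO$, it would act trivially on $O$. Then so would $J$, contrary to the freeness of the action of $\D$.

Suppose that $T_oO$ has no zero weight. By Zariski density, there is $\g\in\D$ whose image in $L$ does not have the eigenvalue $1$ on $T_oO$. The semisimple part $\g_s$ is conjugate into $L$ by an element of $U(\R)$. So it has a real isolated fixed point in $O$. The unipotent part $\g_u$ lies in a connected group that commutes with $\g_s$, hence it fixes this point too. Again this contradicts freeness.

An irreducible module of a complex semisimple group that has dimension at most $4$ and has a zero weight is either trivial or the standard module of $\SO_3$. So $T_o\A^4$ has a trivial summand, and $L$ is a connected semisimple real subgroup of $\SL_3$. Besides the groups listed, the only possibility is $\SO(3)$. In that case $J(\R)$ is amenable, so its discrete subgroup $\D$ is virtually solvable by \cite{Tit}, which is false. $\Box$

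\medskip

{\bf Frames}. Suppose that $L$ is $\SO(2,1)$ or $\SL_3$. Then $\dim Uo\geq 3$. By (F2), the algebra $B:=P^U$ is $\R$ or $\R[z]$, so the perfect group $J$ acts trivially on it. Put
$$Q:=\{f\in P\mid\gu f\subseteq B\}.$$
A {\em frame} of $J$, or of $\La$, is a $J$-stable subspace of $P$ of dimension $4$ that contains $1$ and on which $L$ acts non-trivially.

\begin{lemma}\label{frame}
Let $L$ be $\SO(2,1)$ or $\SL_3$.
\begin{enumerate}
\item There is a unique $J$-submodule $V\subseteq Q/B$ with $Q/B=B\otimes V$. It is irreducible of dimension $3$. Its preimage in $Q$ is denoted by $A$.
\item The group $J$ has at most one frame. If $B=\R$ then $A$ is a frame.
\item If $1,y_1,y_2,y_3$ is a basis of a frame then $P=\R[y_1,y_2,y_3,w]$ for some $w$.
\item The stabilizers in $G_4$ of a frame and of the pair $(B,A)$ are locally bounded.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. The module $Q/B=(P/B)^U$ is non-zero, since $U$ is unipotent. The map $f\mapsto(\xi\mapsto\xi f)$ embeds it in ${\rm Hom}(\gu/[\gu,\gu],B)$. So it is a free $B$-module of finite rank $r$ with no trivial $L$-summand. If $f_1,\ldots,f_r$ represent a basis and the $\xi_i$ span $\gu$ then the matrix $(\xi_if_j)$ has rank $r$. Hence $f_1,\ldots,f_r$ are algebraically independent over $B$, and $r\leq 4$.

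The non-trivial irreducible $L$-modules are absolutely irreducible and have dimension $3$ or at least $5$. Thus $Q/B$ has a single isotypic component, of a type of dimension $3$, and its multiplicity module is free of rank one over $B$. A generator of the multiplicity module is unique up to $B^*=\R^*$, and it determines $V$.

2. Let $A_0$ be a frame. The module $A_0/\R$ is irreducible, so $\gu A_0\subseteq\R$. Also $A_0\not\subseteq B$, because $L$ acts trivially on $B$. Hence the $L$-homomorphism
\begin{equation}\label{onto}
\gu\to(A_0/\R)^*
\end{equation}
is surjective. The image of $A_0$ in $Q/B$ is $cV$ for some $c\in B$. Then $\R=\gu A_0\subseteq cB$, so $c$ is a unit and $A_0\subseteq A$. As an $L$-module, $A$ is the sum of the trivial module $B$ and one copy of $V$. This determines $A_0$. The second claim is clear.

3. By (\ref{onto}), there are $\xi_1,\xi_2,\xi_3\in\gu$ with $\xi_iy_j=\de_{ij}$. Let $C$ be the subscheme $y_1=y_2=y_3=0$. The flows of the derivations $\sum t_i\xi_i$ give an isomorphism
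$$\A^3\times C\to\A^4,\qquad (t,c)\mapsto\exp\Big(\sum t_i\xi_i\Big)c,$$
with inverse $x\mapsto(y(x),\exp(-\sum y_i(x)\xi_i)x)$. By cancellation for the affine line \cite{AEH}, $C\simeq\A^1$.

4. In the coordinates of statement 3, an automorphism that preserves the frame has the form
\begin{equation}\label{triang}
g(y,w)=(\bar gy,\;c_gw+p_g(y)),
\end{equation}
where $\bar g$ is affine, $c_g\in\R^*$ and $p_g$ is a polynomial. Such maps with $\deg p_g\leq m$ form a bounded group for each $m$. This also covers the pair $(B,A)$ when $B=\R$.

Let $B=\R[z]$. A finitely generated group that preserves $B$ and $A$ acts locally finitely on $B$, hence on $A$ by Lemma \ref{bdd}.(2). By the proof of statement 1, $A$ contains a transcendence basis of $P$. So Lemma \ref{bdd}.(1) applies. $\Box$

\medskip

{\bf The Levi factor}. The next proof rests on the idea of the opposite sign lemma of Margulis \cite{Mar}: on the fixed locus of $L$, the displacements of an element and of its inverse cancel. For $\SL_2$, the cancellation has to be repeated along a central series.

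\begin{proposition}\label{levi}
$L=\SO(2,1)$.
\end{proposition}

{\it Proof}. We exclude the other two groups of Lemma \ref{list}.

{\em Case 1: $L=\SL_3$.} By Lemma \ref{list}, $\dim Uo=4$, so $B=\R$. By Lemma \ref{frame}, the group $J$ acts by maps (\ref{triang}), with $c_g=1$ since $J$ is perfect. The linear parts of the maps $\bar g$, $g\in\D$, are Zariski dense in $\SL_3$.

Choose $g\in\D$ such that the linear part of $\bar g$ has no eigenvalue $\pm1$. Its determinant is $1$, so it has no eigenvalue of modulus $1$. Let $y_0$ be the fixed point of $\bar g$. After inverting $g$ if necessary, the expanding affine subspace $\Pi$ through $y_0$ is a plane. Choose $a\in\D$ such that $\bar a\Pi$ is not parallel to $\Pi$, and then $y\in\Pi$ with $\bar ay\in\Pi$.

Put $\tau:=p_g(y_0)$. For fixed $y'\in\Pi$, the points $\bar g^{-k}y'$ converge exponentially to $y_0$, so
$$g^{-k}(y',w)=(\bar g^{-k}y',\;w-k\tau+O(1))\qquad(k\to\infty),$$
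uniformly in $w$. Hence both sequences
$$q_k:=g^{-k}(y,k\tau)\qquad\text{and}\qquad g^{-k}ag^kq_k=g^{-k}(\bar ay,\;k\tau+p_a(y))$$
are bounded in $\R^4$. By properness, the elements $g^{-k}ag^k$ take finitely many values. So $a$ commutes with a positive power of $g$, and $\bar a\Pi=\Pi$, a contradiction.

{\em Case 2: $L=\SL_2$.} Let $\lambda(t):={\rm diag}(t,t^{-1})\in L$, and let $\omega\in L(\R)$ satisfy $\omega\lambda(t)\omega^{-1}=\lambda(t^{-1})$. The centralizer of $\lambda$ in $J$ is $Z={\rm im}(\lambda)\times U_0$, where $U_0\subseteq U$. Let $J^+$ and $J^-$ be the unipotent subgroups given by the positive and the negative weights of $\lambda$ on ${\rm Lie}(J)$. Multiplication identifies $J^-\times Z\times J^+$ with an open subset $\Omega$ of $J$.

By linearizability, the fixed locus of $\lambda$ is $F$. So $U_0$ preserves $F$. Let $u\mapsto\bar u$ denote restriction to $F$, and let $Y=Y^1\supseteq Y^2\supseteq\cdots$ be the lower central series of the image $Y$ of $U_0$. Since $\omega$ fixes $F$ pointwise,
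\begin{equation}\label{weyl}
\overline{\omega u\omega^{-1}}=\bar u\qquad\text{for all }u\in U_0.
\end{equation}

Call a sequence $\g_k\in\D$, indexed by an infinite set of positive integers, {\em expanding} if
$$\g_k=b_kz_kc_k,\qquad z_k=\lambda(t_k)u_k,$$
where $b_k$ and $c_k$ stay in a compact subset of $J(\R)$, $|t_k|\geq e^{\varepsilon k}$ for some $\varepsilon>0$, and $u_k\in U_0(\R)$ with $\|\log u_k\|$ bounded by a polynomial in $k$. Say that it has {\em level $j$} if, in addition, the sequence $\bar u_k$ is relatively compact modulo $Y^j$.

The image of $\D$ in $\SL_2(\R)$ is Zariski dense, so it contains a hyperbolic element. A preimage $g\in\D$ is conjugate in $J(\R)$ to $\lambda(t)u$ with $|t|>1$ and $u\in U_0(\R)$, by the Jordan decomposition. Thus $(g^k)$ is expanding of level $1$.

Let $(\g_k)$ have level $j$. Passing to a subsequence, assume that $b_k\to b$. By Zariski density, choose $a\in\D$ with $\omega b^{-1}ab\in\Omega$. For large $k$,
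$$\omega b_k^{-1}ab_k=n_k^-\lambda(r_k)v_kn_k^+,$$
where the sequences $n_k^\pm\in J^\pm(\R)$, $r_k\in\R^*$ and $v_k\in U_0(\R)$ converge in these groups. Put $z'_k:=\omega z_k^{-1}\omega^{-1}=\lambda(t_k)\,\omega u_k^{-1}\omega^{-1}$. Then
$$\g_k^{-1}a\g_k=\big(c_k^{-1}\omega^{-1}\cdot z'_kn_k^-z_k'^{-1}\big)\;\lambda(t_k^2r_k)u'_k\;\big(z_k^{-1}n_k^+z_k\cdot c_k\big),\qquad u'_k:=\omega u_k^{-1}\omega^{-1}v_ku_k.$$
The elements $z'_kn_k^-z_k'^{-1}$ and $z_k^{-1}n_k^+z_k$ tend to $1$, because the torus contracts exponentially while ${\rm Ad}(u_k^{\pm1})$ grows polynomially. By the Campbell--Hausdorff formula, $\log u'_k$ grows polynomially. So the new sequence is expanding. By (\ref{weyl}), $\bar u'_k=\bar u_k^{-1}\bar v_k\bar u_k$. Since $Y^j$ is central modulo $Y^{j+1}$, the new sequence has level $j+1$.

As $Y$ is nilpotent, we reach an expanding sequence for which $(\bar u_k)$ is relatively compact. Then the points $c_k^{-1}o$ and $\g_kc_k^{-1}o=b_ku_ko$ stay in a compact set. The $\g_k$ take infinitely many values, because $|t_k|\to\infty$. This contradicts properness. $\Box$

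\medskip

{\bf The radical}. Put $\rho(\La):=\La\cap\Rad(H)(\R)$, where $\Rad(H)$ is the solvable radical of $H$. This is a solvable member of $\CP$, and it is normal in $\La$.

\begin{proposition}\label{rad}
Let $\La\in\CN$ and $s:=h(\rho(\La))$.
\begin{enumerate}
\item $\La/\rho(\La)$ is a discrete subgroup of the real group $\SO(2,1)$. Hence $\hd(\La)\leq s+2$, and solvable subgroups of $\La$ have Hirsch length at most $s+1$.
\item $s\leq 1$. If $s=1$ then $\La$ has a frame.
\item If $\rho(\La)\neq 1$ and $\La\subseteq\La'\in\CN$ then $\rho(\La')\neq 1$.
\end{enumerate}
\end{proposition}

{\it Proof}. 1. We have $H/\Rad(H)\simeq L$, and $\La$ is discrete in $H(\R)$. By a theorem of Auslander \cite[Theorem 8.24]{Rag}, the topological closure of the image of $\La$ in $L(\R)$ has solvable identity component. Its Lie algebra is normalized by a Zariski dense subgroup, so it is zero. Thus the image is discrete and acts properly on the hyperbolic plane. Therefore it has $\hd\leq 2$, and its solvable subgroups are virtually cyclic.

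2. Choose a maximal torus $T$ of $\Rad(H)$ that commutes with $L$. By (F3), we may take $o\in F$ to be fixed by $T$. The group $S:=\overline{\rho(\La)}$ is normal in $H$, so $T$ contains a maximal torus of $S$. Let $U_S$ be the unipotent radical of $S$. By Lemma \ref{solv}, the orbit $O:=U_So$ has dimension $s$, and $\rho(\La)$ acts cocompactly on $O(\R)$. The orbit is $L$-stable, so $s\neq 2$ by Lemma \ref{list}.

Suppose that $s\geq 3$. Then $J$ preserves $O$. This is clear if $s=4$. If $s=3$ then $P^{U_S}=\R[z']$ by (F2), the perfect group $J$ fixes $z'$, and $O$ is an irreducible component of a fibre of $z'$. So the group $\rho(\La)\D$ acts properly on $O(\R)$. Its cocompact subgroup $\rho(\La)$ then has finite index, which is impossible as $\D$ is not virtually solvable. Hence $s\leq 1$.

Let $s=1$ and ${\rm Lie}(U_S)=\R\partial$. The perfect group $J$ commutes with $\partial$, and $\partial(o)$ spans the trivial summand of $T_o\A^4$. By Lemma \ref{list}, $\partial$ and $\gu$ together span the tangent space at $o$, hence at a general point. Put
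$$A_0:=\{f\in\ker\partial\mid\gu f\subseteq\R\}.$$
This space is $J$-stable, and $A_0/\R=(\ker\partial/\R)^U\neq 0$. If $f\in A_0$ and $df(o)=0$ then $\gu f=0$ and $\partial f=0$, so $f\in\R$. Thus $f\mapsto df(o)$ embeds $A_0/\R$ in the annihilator of $\partial(o)$, which is an irreducible $L$-module of dimension $3$. So $A_0$ is a frame.

3. Otherwise $\La'$ embeds in $\SO(2,1)$. Its subgroup $\La$ is not virtually solvable, so it is Zariski dense there. Hence $\La$ has no non-trivial solvable normal subgroup. $\Box$

\medskip

{\bf The maximal locally bounded subgroups}. Let $\CM$ be the set of maximal locally bounded subgroups of $\G$ that contain a member of $\CN$.

\begin{proposition}\label{max}
\begin{enumerate}
\item Let $D$ be a member of $\CM$ or an intersection of two members. The groups of $\CN$ that lie in $D$, if there are any, form a directed set with union $D$.
\item Every $M\in\CM$ is its own normalizer in $\G$.
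\item Every $\La\in\CN$ lies in one or two members of $\CM$. It lies in only one if $\rho(\La)\neq 1$.
\end{enumerate}
\end{proposition}

{\it Proof}. 1. The closures of the finitely generated subgroups of $M\in\CM$ form a directed set. Their union is locally bounded, so it equals $M$. Hence $D$ contains the closure of each of its finitely generated subgroups. The statement follows, since every member of $\CP$ is the closure of a finitely generated subgroup.

2. Write $(B_\La,A_\La)$ for the pair that Lemma \ref{frame} attaches to $\La\in\CN$. The construction is compatible with conjugation.

Let $\La\subseteq\La'$ in $\CN$, and mark the objects attached to $\La'$ with a prime. Then $J\subseteq J'$. By Proposition \ref{levi}, $L$ is also a Levi subgroup of $J'$, and so $U\subseteq U'$. Therefore $B'\subseteq B$, and a frame of $\La'$ is a frame of $\La$.

Suppose in addition that $\trdeg B'=\trdeg B$. Then $B'=B$ by (F2), and so $Q'\subseteq Q$. The $B$-modules $Q'/B$ and $Q/B$ both have rank $3$. The quotient $Q/Q'$ is torsion-free, because $B$ is algebraically closed in $P$. Hence $Q'=Q$ and $A'=A$.

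Now consider the groups $\La\in\CN$ in $M$ for which $\trdeg B_\La$ is least. By statement 1 and the previous paragraph, they all have the same pair, say $(B_M,A_M)$. The normalizer of $M$ permutes these groups, so it preserves the pair. By Lemma \ref{frame}.(4) and the maximality of $M$, both $M$ and its normalizer are equal to the stabilizer of $(B_M,A_M)$ in $\G$.

3. By Zorn's lemma, $\La$ lies in some $M\in\CM$. If $\trdeg B_\La=\trdeg B_M$ then $(B_M,A_M)=(B_\La,A_\La)$. Otherwise $B_M=\R$, and $A_M$ is the frame of an overgroup of $\La$, hence the unique frame of $\La$. Since the pair determines $M$, there are at most two possibilities.

Let $\rho(\La)\neq 1$. By Proposition \ref{rad}, every $\La'\in\CN$ containing $\La$ has a frame. By uniqueness, this frame is $\La'$-stable and equals the frame $A_0$ of $\La$. By statement 1, $M$ preserves $A_0$. By Lemma \ref{frame}.(4), $M$ is the stabilizer of $A_0$ in $\G$. $\Box$

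\section{The polynomial crystallographic groups in dimension at most four}\label{SM}

It remains to verify the two estimates of Proposition \ref{crit}.

\begin{theorem}\label{main}
Let $n\leq 4$. Every polynomial crystallographic subgroup $\G$ of $G_n$ is bounded and virtually polycyclic.
\end{theorem}

{\it Proof}. Replacing $\G$ by $\G\times\Z^{4-n}$, where the second factor acts by translations in new variables, we may assume that $n=4$. We may also assume that $\G$ is neat.

Let $X$ be $\CN$ or $X_\La\cap\CN$. For a subgroup $D$ of $\G$, let $C[X;D]$ be the subcomplex of $C[X]$ spanned by the chains of subgroups of $D$. By Proposition \ref{max}.(3), the largest group of any chain lies in one or two members of $\CM$. So there is an exact sequence
\begin{equation}\label{MV}
0\to C':=\bigoplus_{\{M,M'\}}C[X;M\cap M']\to C:=\bigoplus_{M\in\CM}C[X;M]\to C[X]\to 0,
\end{equation}
where the first sum is over the two-element subsets of $\CM$. It is equivariant when each summand of $C'$ is twisted by the sign of the permutation of $\{M,M'\}$. By Proposition \ref{max}.(2), the stabilizer of $M$ in $\G$ is $M$, and the stabilizer of $\{M,M'\}$ contains $M\cap M'$ with index at most $2$. Below, $D$ stands for $M$ or $M\cap M'$.

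{\em Condition (i).} Let $X=\CN$. By Proposition \ref{max}.(1), each non-zero summand $C[X;D]$ is quasi-isomorphic to $\Q$, and $D$ is a directed union of groups $\La\in\CN$. By Proposition \ref{rad}, these groups have $\hd(\La)\leq 3$. If $D=M\cap M'$ then they have $\rho(\La)=1$, by Proposition \ref{max}.(3), and so $\hd(\La)\leq 2$. Homology commutes with directed unions. Therefore $\fd_\G(C)\leq 3$ and $\fd_\G(C')\leq 2$. By (\ref{ses}), $\fd_\G C[\CN]\leq 3$.

{\em Condition (ii).} Let $\La\in\CP$ be solvable and $X=X_\La\cap\CN$. Consider a non-zero summand $C[X;D]$. The poset
$$I:=\{\La'\in\CN\mid\La\subseteq\La'\subseteq D\}$$
is non-empty and directed, and $C[X;D]$ is the chain complex of the pair $(|I|,|I\setminus X|)$.

If $D\cap N_\La\neq\La$ then $I\setminus X$ is a non-empty upper subset of $I$. So it is directed too, and the summand is acyclic. If $D\cap N_\La=\La$ then $I\subseteq X$. In this case the summand is quasi-isomorphic to $\Q$, and its stabilizer in $W_\La$ has order at most $2$. Hence
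$$\fd_{W_\La}(C)\leq 0,\qquad\fd_{W_\La}(C')\leq 0.$$
We have to prove that $\fd_{W_\La}C[X]\leq 2-h(\La)$.

Case 1: $h(\La)\leq 1$. By (\ref{ses}) and (\ref{MV}), $\fd_{W_\La}C[X]\leq 1$.

Case 2: $h(\La)=2$. Every $\La'\in\CN$ containing $\La$ has $\rho(\La')\neq 1$, by Proposition \ref{rad}.(1). So $C'=0$ by Proposition \ref{max}.(3), and $\fd_{W_\La}C[X]\leq 0$.

Case 3: $h(\La)\geq 3$. By Proposition \ref{rad}.(1,2), $X$ is empty and $C[X]=0$.

Both conditions hold, and Proposition \ref{crit} completes the proof. $\Box$

\begin{corollary}\label{bieb}
Let $n\leq 4$.
\begin{enumerate}
\item A torsion-free group is isomorphic to a polynomial crystallographic subgroup of $G_n$ iff it is virtually polycyclic of Hirsch length $n$.
\item Every isomorphism between polynomial crystallographic subgroups of $G_n$ is conjugation by an element of $G_n$.
\item A closed $n$-manifold whose fundamental group has a non-abelian free subgroup is not the quotient of $\R^n$ by a subgroup of $G_n$ acting freely and properly. In particular, this applies to closed hyperbolic manifolds of dimension $3$ and $4$.
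\end{enumerate}
\end{corollary}

{\it Proof}. 1. One implication is Theorem \ref{main} together with (F1). The other is the existence theorem of \cite{DI}; the action it provides is faithful because it is proper and the group is torsion-free.

2. By Theorem \ref{main}, an isomorphism gives two bounded polynomial crystallographic actions of one virtually polycyclic group. They are conjugate in $G_n$ by \cite[Theorem 1]{BD}.

3. A virtually polycyclic group has no non-abelian free subgroup. $\Box$

\end{document}
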